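\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\S{\mathbb{S}}
\def\F{\mathcal{F}}
\def\CO{\mathcal{O}}
\def\CS{\mathcal{S}}
\def\ball{\mathsf{B}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The Kaplan--Yorke formula for hypoelliptic SDEs\\ driven by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimension of the stationary state of a stochastic differential equation driven by fractional Brownian motion, conditional on the past of the noise. Suppose that the top Lyapunov exponent is not zero and that the motion of tangent directions satisfies H\"ormander's condition above a single point. Then this conditional law is exact dimensional, and its dimension is the one conjectured by Kaplan and Yorke. This holds for every Hurst parameter $H>\frac14$, and for every $H\in(0,1)$ if the noise is additive. It applies to generic drifts and to the Lorenz equations, and it shows that the weakly damped Lorenz~96 model has a fractal stationary state.

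The proof rests on a sharp bound on negative moments of the Jacobian in directions that do not anticipate the noise. It uses neither the Markov property nor invariant manifolds.
\end{abstract}

\section{Introduction}

This article is concerned with the geometry of the stationary solutions to stochastic differential equations (SDEs)
\begin{equation}\label{e:SDE}
dX_t = V_0(X_t)\,dt+\sum_{i=1}^d V_i(X_t)\circ dB^i_t\;,\qquad X_t\in\R^n\;,\quad n\ge2\;,
\end{equation}
where the $B^i$ are independent fractional Brownian motions (fBm) with a common Hurst parameter $H$. Unless $H=\frac12$, the noise has memory and the solutions are not Markov.

The ergodic theory of \eqref{e:SDE} was initiated by Hairer \cite{Hai05}. In his framework, an invariant measure is a joint law of the present state and the past of the noise. Existence and uniqueness were obtained in \cite{Hai05} for additive noise, in \cite{HO07} for elliptic equations, and by Hairer and Pillai \cite{HP11,HP13} under H\"ormander's bracket condition. Rates of convergence can be found in \cite{Hai05,DPT19,LS22}, and smoothness of densities in \cite{BH07,HP11,CHLT15}.

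These results describe the law of $X$ after averaging over the noise, or at least over its recent history. The invariant measure contains much more, namely the \emph{sample measures}
\[
\mu_\omega=\text{law of $X_0$, given the whole past $\omega$ of the noise.}
\]
The measure $\mu_\omega$ is the random counterpart of the natural measure on an attractor. It records what the noise leaves undetermined about the state. When solutions synchronise, a situation studied for fBm in \cite{BG26}, it is a point mass. For a chaotic system one expects a fractal. We are not aware of an earlier result on its dimension in that case when $H\neq\frac12$.

There is a classical prediction for this dimension. Let $\lambda_1\ge\dots\ge\lambda_n$ be the Lyapunov exponents and set
\begin{equation}\label{e:KY}
\begin{gathered}
\Lambda(s)=\lambda_1+\dots+\lambda_k+(s-k)\lambda_{k+1}\quad\text{for } s\in[k,k+1]\;,\\
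D_{\mathrm{KY}}=\max\{s\in[0,n]:\Lambda(s)\ge0\}\;.
\end{gathered}
\end{equation}
Kaplan and Yorke \cite{KY79,FKYY83} conjectured that the natural measure of a typical dynamical system has dimension $D_{\mathrm{KY}}$. The upper bound is a general fact \cite{DO80,Led81}. Equality holds for SRB measures on surfaces \cite{You82}, but it has exceptions in higher dimensions. The closest predecessor of our work is the theorem of Ledrappier and Young \cite{LY88}. They proved the formula for compositions of \emph{independent} random diffeomorphisms of a compact manifold, under non-degeneracy assumptions on the induced motion of tangent subspaces or of pairs of points. Their argument has two pillars:
\begin{itemize}
\item Pesin theory and the relations between entropy, exponents and partial dimensions of \cite{LY85};
\item the independence of the sample measure, which is determined by the past, from the stable foliations, which are determined by the future.
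\end{itemize}
For fBm, the past and the future are strongly correlated. Moreover, the models of interest live on $\R^n$ and have unbounded coefficients.

Our non-degeneracy assumption concerns the vector fields
\begin{equation}\label{e:lift}
\tilde V_i(x,v)=\bigl(V_i(x),\,DV_i(x)v-\langle v,DV_i(x)v\rangle v\bigr)
\end{equation}
on $\R^n\times\S$, where $\S$ is the unit sphere of $\R^n$. They describe the motion of a point together with a tangent direction. We prove the following.

\begin{theorem}\label{thm:main}
Let $H\in(\frac14,1)$, or let $H\in(0,1)$ and $V_1,\dots,V_d$ be constant. Suppose that the $V_i$ are smooth with derivatives of polynomial growth and that solutions do not explode. Consider an ergodic invariant measure for \eqref{e:SDE} with moments of all orders (Assumption~\ref{ass:standing}). Suppose that, for some $x_*$ in the support of the law of $X_0$, the $\tilde V_i$ satisfy H\"ormander's condition on $\{x_*\}\times\S$ (Assumption~\ref{ass:Hor}).

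If $\lambda_1\ne0$ then, for almost every $\omega$,
\begin{equation}\label{e:main}
\lim_{r\to0}\frac{\log\mu_\omega(\ball(x,r))}{\log r}=D_{\mathrm{KY}}\qquad\text{for $\mu_\omega$-almost every $x$,}
\end{equation}
where $\ball(x,r)$ is the closed ball of radius $r$ around $x$.
\end{theorem}

In particular $\mu_\omega$ has Hausdorff dimension $D_{\mathrm{KY}}$, and any random attractor that carries it has at least this dimension.

\begin{remark}
Under the hypotheses of the main theorem of \cite{HP11}, the law of the stationary solution is unique, and it has moments of all orders by \cite[Prop.~4.6]{HO07} and the bounds in \cite[Sec.~3]{HP11}. Ergodic invariant measures exist by Lemma~\ref{lem:components}. In that setting one therefore only has to check the brackets of the $\tilde V_i$ above one point. For non-degenerate additive noise this condition holds for generic drifts and for the Lorenz equations, whatever the amplitude of the noise; see Section~\ref{sec:examples}.
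\end{remark}

\begin{remark}
The theorem appears to be new also for $H=\frac12$. The state space is not compact, the bracket condition involves only lines and only one fibre, and the exponents $\lambda_2,\dots,\lambda_n$ are allowed to vanish or to coincide.
\end{remark}

\begin{remark}
H\"ormander's condition for the $V_i$ themselves is not sufficient. Take a system with $0<D_{\mathrm{KY}}<n$ and append the equation $dY=-aY\,dt+dB^{d+1}$. The new sample measure is the product of the old one with a point mass, whereas $D_{\mathrm{KY}}$ increases strictly if $a>0$ is small. In the critical case $\lambda_1=0$ we only prove the upper bound in \eqref{e:main}.
\end{remark}

Deciding the sign of $\lambda_1$ for a given equation is a separate problem, and we do not solve it in general. One case where it can be settled is the Lorenz~96 model
\begin{equation}\label{e:L96}
dX^m=\bigl((X^{m+1}-X^{m-2})X^{m-1}-\eps X^m\bigr)\,dt+q_m\,dB^m\;,\qquad m\in\mathbb{Z}/n\mathbb{Z}\;.
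\end{equation}
Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS22} showed that it is chaotic for $H=\frac12$ and small $\eps$. We show that this persists for nearby $H$ and obtain an unconditional statement.

\begin{theorem}\label{thm:L96}
Let $n\ge7$, $q_1q_2\neq0$ and $\delta\in(0,1)$. For every sufficiently small $\eps>0$ there is an open interval around $\frac12$ such that, for $H$ in this interval, \eqref{e:L96} admits ergodic invariant measures and each of them satisfies \eqref{e:main} with
\[
D_{\mathrm{KY}}=n-\frac{n\eps}{|\lambda_n|}\in(n-\delta,n)\;.
\]
\end{theorem}

The lower bound in \eqref{e:main} is the heart of the matter. We transport a smooth cloud of points with the flow and watch its Riesz potential of order $s$ at the position $X_t$. If the dimension were smaller than $s$, this potential would have to diverge. On the other hand, a Cameron--Martin shift on one time interval randomises tangent directions, while changing neither the past nor the noise that follows. We deduce that the logarithm of the potential, when large, decreases at rate $\Lambda(s)$. The two facts are incompatible if $\Lambda(s)>0$.

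Potentials were first combined with singular values by Falconer \cite{Fal88}, for self-affine sets; see \cite{JPS07} for self-affine measures with random errors. Negative powers of the distance were used as Lyapunov functions for Brownian flows by Baxendale and Stroock \cite{BS88}. Their expectations are governed by moment Lyapunov exponents. Here we integrate over the cloud first and then take a logarithm, which brings out the almost sure exponents.

The article is organised as follows. Section~\ref{sec:prelim} fixes the framework and Section~\ref{sec:bounds} contains local estimates on the flow. In Section~\ref{sec:nondeg} we prove the bound on negative moments of the Jacobian. Theorem~\ref{thm:main} is proved in Section~\ref{sec:dim}. Section~\ref{sec:examples} treats the examples, including Theorem~\ref{thm:L96}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General framework}

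If $H>\frac14$, we fix $\gamma\in(\frac14,H)$ with $1/\gamma\notin\mathbb{N}$, and with $\gamma>\frac12$ if $H>\frac12$. We let $\Omega$ be the Polish space of geometric $\gamma$-H\"older rough paths over $\R^d$ indexed by $\R$, with the topology of convergence on compact intervals. For $H>\frac12$ these are ordinary paths, and \eqref{e:SDE} is a Young equation as in \cite{HP11}. If the noise is additive, we may instead fix any $\gamma\in(0,H)$ and let $\Omega$ be the closure of the smooth paths vanishing at $0$ in the local $\gamma$-H\"older topology. Then \eqref{e:SDE} becomes an ordinary differential equation after subtracting the noise.

We write $\theta_t$ for the time shift on $\Omega$ and $\F_t$ for the $\sigma$-algebra generated by the increments on $(-\infty,t]$. The homogeneous H\"older norm on an interval $I$ is $\|\omega\|_I$, and $\Omega_1$ is the space of restrictions to $[0,1]$. Let $\CS$ be the space of continuous piecewise linear paths $h\colon\R\to\R^d$ that vanish on $(-\infty,0]$ and are constant on $[1,\infty)$. The flow of \eqref{e:SDE} from time $u$ to time $t$ is $\phi^\omega_{u,t}$, and $\phi_t^\omega=\phi^\omega_{0,t}$.

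We use the following facts from \cite[Ch.~9, 11 and 15]{FV10}. They are elementary for additive noise.
\begin{itemize}
\item[(R1)] Two-sided fBm has a canonical lift to $\Omega$. Its law $\P_H$ is invariant and ergodic under $\theta$, and $\|\omega\|_I$ has moments of all orders for bounded $I$. The restriction to $[0,1]$ charges every non-empty open subset of $\Omega_1$.
\item[(R2)] The group $\CS$ acts on $\Omega$ by translations $\omega\mapsto\omega+h$, and for each $h$ the lift of $B+h$ is almost surely the translate of the lift of $B$. The action is jointly continuous when $h$ ranges over a finite-dimensional space $E\subset\CS$.
\item[(R3)] Suppose that the $V_i$ are bounded with all their derivatives. Then $\phi^\omega_{u,t}$ is a diffeomorphism, and $\phi_{u,t}^{\omega+\xi}(x)$ is smooth in $(x,\xi)\in\R^n\times E$, with derivatives that are jointly continuous in $(\omega,x,\xi)$. There is a constant $C_0$, independent of the $V_i$, with the following property. If their $C^8$ norms are at most $L\ge1$ and $L(1+\|\omega\|_{[u,t]})(t-u)^\gamma\le1$, then $D\phi_{u,t}^\omega$, its inverse and $D^2\phi^\omega_{u,t}$ are bounded by $C_0$.
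\end{itemize}

Suppose now only that the $V_i$ are smooth and that solutions do not explode. By localisation, the smoothness and continuity statements in (R3) remain true, and $\phi^\omega_{u,t}$ is an injective local diffeomorphism. Define
\[
\Theta_t(\omega,x)=(\theta_t\omega,\phi_t^\omega(x))\;,\qquad t\ge0\;.
\]

\begin{definition}\label{def:inv}
An \emph{invariant measure} for \eqref{e:SDE} is a $\Theta$-invariant probability measure $\P(d\omega,dx)=\P_H(d\omega)\,\mu_\omega(dx)$ on $\Omega\times\R^n$ such that $\omega\mapsto\mu_\omega$ is $\F_0$-measurable.
\end{definition}

This is the notion of \cite{Hai05,HO07,HP11}, written on two-sided paths: one recovers their measure by forgetting the future. The measurability requirement excludes stationary solutions that anticipate the noise.

\begin{assumption}\label{ass:standing}
The $V_i$ are smooth and each of their derivatives grows at most polynomially. For every $\omega\in\Omega$ and every initial condition, the solution exists for all positive times. We are given an ergodic invariant measure $\P$ under which $X_t=\phi^\omega_t(x)$ satisfies $\E\sup_{t\in[0,1]}|X_t|^p<\infty$ for all $p\ge1$.
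\end{assumption}

This assumption is in force until the end of Section~\ref{sec:dim}. The maps $\Theta_t$ are injective and preserve $\P$, so they are invertible up to null sets. Hence $X_t$ is defined for negative times too. Invariance also gives $\mu_{\theta_t\omega}=(\phi^\omega_t)_*\mu_\omega$ almost surely.

\subsection{Perturbing the future of the noise}

The Cameron--Martin norm of two-sided fBm is
\[
\|h\|_H^2=c_H\int_\R|\widehat{h'}(\lambda)|^2\,|\lambda|^{2H-1}\,d\lambda\;.
\]
It is finite on $\CS$, because the Fourier transform of a compactly supported step function is $O((1+|\lambda|)^{-1})$. We write $W(h)$ for the Wiener integral of $h$, which is linear in $h$.

We allow the probability space to be enlarged. A random variable $Z$ with values in a Polish space is called \emph{adapted at time $t$} if the conditional law of $(X_t,Z)$ given $\omega$ is $\F_t$-measurable. By Definition~\ref{def:inv}, constants are adapted at every time. If $Z$ is adapted at time $t$ and $u\ge t$, then every measurable function of $X_t$, $Z$ and the noise up to time $u$ is adapted at time $u$.

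The next two lemmas are our substitute for independence.

\begin{lemma}\label{lem:CM}
If $Z$ is adapted at time $0$, $h\in\CS$ and $F\ge0$ is measurable, then
\[
\E\,F(\omega+h,X_0,Z)=\E\Bigl[F(\omega,X_0,Z)\,e^{W(h)-\|h\|_H^2/2}\Bigr]\;.
\]
\end{lemma}

\begin{proof}
The conditional law of $(X_0,Z)$ is the same for $\omega$ and for $\omega+h$, since these paths agree on $(-\infty,0]$. Integrate $F$ against it and apply the Cameron--Martin theorem.
\end{proof}

\begin{lemma}\label{lem:support}
Let $x$ belong to the support of the law of $X_0$. Then $(X_0,\omega|_{[0,1]})$ charges every open subset of $\R^n\times\Omega_1$ that meets $\{x\}\times\Omega_1$.
\end{lemma}

The proof is given in the appendix.

\subsection{Notations and definitions}

The letter $M$ denotes a finite constant that may change from line to line. We set $J_{u,t}=D\phi^\omega_{u,t}(X_u)$. For an invertible matrix $A$ with singular values $a_1(A)\ge\dots\ge a_n(A)$, we write
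\[
\Phi^s(A)=a_1(A)\cdots a_k(A)\,a_{k+1}(A)^{s-k}\;,\qquad s\in[k,k+1]\;.
\]
Note that $\Phi^s(AA')\le\Phi^s(A)\|A'\|^s$. The following bound is due to Falconer \cite{Fal88}. Its short proof is recalled in the appendix.

\begin{lemma}\label{lem:Falconer}
If $s\in(0,n)$ is not an integer, then $\int_\S|Aw|^{-s}\,dw\le M/\Phi^s(A)$ for all invertible $A$.
\end{lemma}

The flow generated by the vector fields \eqref{e:lift} is
\[
\tilde\phi^\omega_t(x,v)=\Bigl(\phi_t^\omega(x),\frac{D\phi_t^\omega(x)v}{|D\phi_t^\omega(x)v|}\Bigr)\;.
\]
Set $\mathcal V_1=\{\tilde V_1,\dots,\tilde V_d\}$ and $\mathcal V_{k+1}=\{[\tilde V_i,U]:0\le i\le d,\ U\in\mathcal V_k\}$.

\begin{assumption}\label{ass:Hor}
There is a point $x_*$ in the support of the law of $X_0$ such that, for every $v\in\S$, the vector fields in $\bigcup_k\mathcal V_k$ span the tangent space of $\R^n\times\S$ at $(x_*,v)$.
\end{assumption}

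\section{Estimates on the solutions}\label{sec:bounds}

We need to compare the flow with its linearisation around the stationary solution. The neighbourhood on which this is possible is random, and all that matters is that its radius has an integrable logarithm.

\begin{lemma}\label{lem:local}
For every $N\ge1$ there is a random variable $\rho=\rho_N(\omega,X_0)\in(0,1]$ with $\E|\log\rho|<\infty$ such that, with $f=\phi^\omega_N$, $x=X_0$ and $J=J_{0,N}$,
\begin{align}
\|J_{0,t}\|,\ \|J_{0,t}^{-1}\|&\le\rho^{-1}&&\text{for }t\in[0,N]\;,\label{e:loc1}\\
|f(y)-f(x)-J(y-x)|&\le\tfrac12\rho^{-1}|y-x|^2&&\text{for }|y-x|\le\rho\;,\label{e:loc2}\\
|f(y)-f(x)|&\ge\tfrac12\min\bigl(|J(y-x)|,\rho^3\bigr)&&\text{for all }y\in\R^n\;.\label{e:loc3}
\end{align}
\end{lemma}

\begin{proof}
Let $R=\sup_{t\le N}|X_t|$. Multiply the $V_i$ by a cutoff that equals $1$ on $\ball(0,R+1)$ and vanishes outside $\ball(0,R+2)$. (For additive noise, only $V_0$ is modified.) The new vector fields have $C^8$ norms at most $L=M(1+R)^p$, for some fixed $p$. Divide $[0,N]$ into
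\[
m\le M\bigl(L(1+\|\omega\|_{[0,N]})\bigr)^{1/\gamma}
\]
intervals on which the last part of (R3) applies. By the chain rule, the first two derivatives of the modified flow and the inverse of the first are bounded by $e^{Mm}$, uniformly on $[0,N]\times\R^n$. Set $\rho=e^{-Mm}$. Its logarithm is integrable by (R1) and Assumption~\ref{ass:standing}.

A modified solution that starts in $\ball(x,\rho)$ stays within distance $1$ of $X$, so it solves the original equation. This proves \eqref{e:loc1} and \eqref{e:loc2}.

For $|y-x|\le\rho^2$, the right hand side of \eqref{e:loc2} is at most $\frac12\rho|y-x|\le\frac12|J(y-x)|$, which gives \eqref{e:loc3} for such $y$. In particular $|f(y)-f(x)|\ge\frac12\rho^3$ on the sphere $|y-x|=\rho^2$. Since $f$ is an open map, the image of $\ball(x,\rho^2)$ therefore contains the open ball of radius $\frac12\rho^3$ around $f(x)$. Since $f$ is injective, no other point is mapped into that ball.
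\end{proof}

By \eqref{e:loc1}, Kingman's subadditive ergodic theorem applies to the exterior powers of $J_{0,t}$. The Lyapunov exponents are the constants $\lambda_j$ such that, as $N\to\infty$ along the integers,
\begin{equation}\label{e:Kingman}
\frac1N\log a_j(J_{0,N})\to\lambda_j\;,\qquad\text{and hence}\qquad\frac1N\log\Phi^s(J_{0,N})\to\Lambda(s)\;,
\end{equation}
almost surely and in $L^1$. From now on $N$ is an integer.

\section{Non-degeneracy of the linearised flow}\label{sec:nondeg}

In this section Assumption~\ref{ass:Hor} holds and $s\in(0,n)$ is not an integer. For a random probability measure $\pi$ on $\S$, set
\[
Q_N(\pi)=\int_\S|J_{0,N}v|^{-s}\,\pi(dv)\;.
\]
If $\pi$ were uniform, Lemma~\ref{lem:Falconer} and \eqref{e:Kingman} would show that $Q_N(\pi)$ is at most of order $e^{-N\Lambda(s)}$. Our aim is to obtain the same bound for \emph{every} adapted $\pi$, however singular.

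\begin{theorem}\label{thm:contraction}
For every $\eps>0$,
\[
\lim_{N\to\infty}\ \sup_\pi\ \P\Bigl(Q_N(\pi)>e^{-N(\Lambda(s)-\eps)}\Bigr)=0\;,
\]
where the supremum runs over all $\pi$ that are adapted at time $0$.
\end{theorem}

\subsection{A regular control}

Since $\pi$ may charge all directions, we need a single driving path near which the noise is effective for all $v$ at once. The argument below is a deterministic version of the usual induction over brackets, compare \cite{BH07,HP13}.

\begin{lemma}\label{lem:control}
There are a Lipschitz path $\omega_*$ and a finite-dimensional space $E\subset\CS$ such that, for every $v\in\S$, the map $E\ni\xi\mapsto\tilde\phi_1^{\omega_*+\xi}(x_*,v)$ is a submersion at $\xi=0$.
\end{lemma}

\begin{proof}
Partition $[0,1]$ into $d+1$ measurable sets, each of which has positive measure in every subinterval. Let $\dot\omega_*$ take the values $0,e_1,\dots,e_d$ on these sets. Fix $z=(x_*,v)$ and write $\tilde\phi_t=\tilde\phi_t^{\omega_*}$. By variation of constants, the derivative of the end point in a direction $h\in\CS$ is
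\[
D\tilde\phi_1(z)\sum_{i=1}^d\int_0^1D\tilde\phi_t(z)^{-1}\tilde V_i(\tilde\phi_t(z))\,\dot h^i(t)\,dt\;.
\]
Suppose that these vectors do not span the tangent space. Then there is a covector $p\ne0$ at $z$ such that the continuous function
\[
f_U(t)=\bigl\langle p,D\tilde\phi_t(z)^{-1}U(\tilde\phi_t(z))\bigr\rangle
\]
vanishes on $[0,1]$ for every $U\in\mathcal V_1$. For any smooth $U$, the function $f_U$ is Lipschitz and
\[
\dot f_U=f_{[\tilde V_0,U]}+\sum_{i=1}^d\dot\omega_*^i\,f_{[\tilde V_i,U]}\qquad\text{almost everywhere.}
\]
Assume that $f_U\equiv0$. Looking at the times where $\dot\omega_*=0$, we see that $f_{[\tilde V_0,U]}$ vanishes on a dense set, hence everywhere. Looking at the times where $\dot\omega_*=e_i$, we then obtain $f_{[\tilde V_i,U]}\equiv0$. By induction, $f_U(0)=0$ for all $U\in\bigcup_k\mathcal V_k$, which contradicts Assumption~\ref{ass:Hor}.

Thus, for each $v$, finitely many directions $h$ suffice to span the tangent space. The same directions work for nearby $v$, and $\S$ is compact.
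\end{proof}

Fix a Euclidean norm on $E$. Let $E_\eta$ be the closed ball of radius $\eta$ and let $\kappa$ be the uniform probability measure on it. We regard subsets of $\R^n\times\Omega_1$ as subsets of $\R^n\times\Omega$.

\begin{proposition}\label{prop:G}
There are $\eta>0$, a bounded set $K\subset\R^n$, an open set $\CO\subset\R^n\times\Omega_1$ and an event $G$ with $\P(G)>0$ such that the following hold.
\begin{itemize}
\item[(a)] Let $(x,\omega)\in\CO$ and $v\in\S$. Then $|D\phi_1^{\omega+\xi}(x)v|\ge1/M$ for all $\xi\in E_\eta$. The image of $\kappa$ under $\xi\mapsto\tilde\phi_1^{\omega+\xi}(x,v)$ has a density bounded by $M\one_{K\times\S}$.
\item[(b)] On $G$, one has $(X_0,\omega+\xi)\in\CO$ for all $\xi\in E_\eta$.
\item[(c)] For every $Z$ adapted at time $0$, every measurable $F\ge0$ and every $\xi\in E_\eta$,
\[
\E\bigl[\one_G\,F(\omega,X_0,Z)\bigr]\le M\,\E\bigl[\one_\CO(X_0,\omega)\,F(\omega+\xi,X_0,Z)\bigr]\;.
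\]
\end{itemize}
\end{proposition}

\begin{proof}
Fix $v_0\in\S$ and a chart around $\tilde\phi_1^{\omega_*}(x_*,v_0)$. By Lemma~\ref{lem:control}, we can split $E=E'\oplus E''$ orthogonally so that the derivative of the end point along $E'$ is an invertible map $T$. By continuity, this derivative stays within $\frac12\|T^{-1}\|^{-1}$ of $T$ when $(x,\omega,v)$ is near $(x_*,\omega_*,v_0)$ and $\xi$ lies in a small ball. On each slice of that ball parallel to $E'$, the end point map is then injective, with Jacobian bounded from below. Fubini's theorem shows that the image of Lebesgue measure on the ball has a bounded density.

Cover $\S$ by finitely many such neighbourhoods. This gives the density bound in (a) for a neighbourhood $\CO$ of $(x_*,\omega_*)$ and all sufficiently small $\eta$, with $M$ depending on $\eta$. The remaining statements in (a) follow from continuity, after shrinking $\CO$ and $\eta$.

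By (R2), we can decrease $\eta$ and find a neighbourhood $\CO'$ of $(x_*,\omega_*)$ such that $(x,\omega+\xi)\in\CO$ whenever $(x,\omega)\in\CO'$ and $\xi\in E_\eta$. Set
\[
G=\{(X_0,\omega)\in\CO'\}\cap\Bigl\{\sup_{\xi\in E_\eta}|W(\xi)|\le R\Bigr\}\;.
\]
By Lemma~\ref{lem:support}, $\P(G)>0$ for $R$ large enough, and (b) is clear. For (c), note that $\one_\CO(X_0,\omega)\ge\one_{\CO'}(X_0,\omega+\xi)$. By Lemma~\ref{lem:CM}, the expectation on the right is therefore at least
\[
\E\Bigl[\one_{\CO'}(X_0,\omega)\,F(\omega,X_0,Z)\,e^{W(\xi)-\|\xi\|_H^2/2}\Bigr]\;,
\]
and the exponential is bounded from below on $G$.
\end{proof}

\subsection{Negative moments of the Jacobian}

\begin{lemma}\label{lem:moment}
There is a constant $M$ such that, for all real $t\ge1$ and all $\pi$ adapted at time $0$,
\[
\E\Bigl[\one_G\,\Phi^s(J_{1,t})\int_\S|J_{0,t}v|^{-s}\,\pi(dv)\Bigr]\le M\;.
\]
\end{lemma}

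\begin{proof}
Apply Proposition~\ref{prop:G}(c) with $Z=\pi$ and average over $\xi$ with respect to $\kappa$. The shift by $\xi$ does not affect the noise after time $1$, so it does not affect the function $A(y)=D\phi^\omega_{1,t}(y)$. Writing $(y_\xi,w_\xi)=\tilde\phi_1^{\omega+\xi}(X_0,v)$, we obtain the upper bound
\[
M\,\E\Bigl[\one_\CO(X_0,\omega)\int_\S\int_{E_\eta}\frac{\Phi^s(A(y_\xi))}{|A(y_\xi)w_\xi|^{s}\,|D\phi_1^{\omega+\xi}(X_0)v|^{s}}\,\kappa(d\xi)\,\pi(dv)\Bigr]\;.
\]
By Proposition~\ref{prop:G}(a) and Lemma~\ref{lem:Falconer}, the inner integral is at most
\[
M\int_K\Phi^s(A(y))\int_\S|A(y)w|^{-s}\,dw\,dy\le M\;.
\]
This bound does not depend on $\omega$, $v$ or $t$.
\end{proof}

The event $G$ may have small probability. However, it occurs sooner or later, and the waiting time is negligible as $N\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Let $G_r=\Theta_r^{-1}G$. The essential union of the $G_r$, $r\ge0$, is invariant and has positive probability, so it has probability one. Given $\delta>0$, we can therefore find finitely many times $r$ such that the corresponding $G_r$ cover a set of probability at least $1-\delta$.

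Fix one of these times and let $N\ge r+1$. The image $\pi_r$ of $\pi$ under $v\mapsto J_{0,r}v/|J_{0,r}v|$ is adapted at time $r$, and
\[
\Phi^s(J_{0,N})\,Q_N(\pi)\le\Bigl(\|J_{0,r+1}\|^s\,\|J_{0,r}^{-1}\|^s\Bigr)\Bigl(\Phi^s(J_{r+1,N})\int_\S|J_{r,N}w|^{-s}\,\pi_r(dw)\Bigr)\;.
\]
The first factor is finite and depends on neither $N$ nor $\pi$. By Lemma~\ref{lem:moment} and stationarity, the integral of the second factor over $G_r$ is at most $M$. Hence
\[
\limsup_{N\to\infty}\ \sup_\pi\ \P\bigl(\Phi^s(J_{0,N})\,Q_N(\pi)>e^{\eps N/2}\bigr)\le\delta\;.
\]
Since $\delta$ is arbitrary, the claim follows from \eqref{e:Kingman}.
\end{proof}

\section{The dimension formula}\label{sec:dim}

Denote by $\underline d$ and $\overline d$ the lower and upper limits, as $r\to0$, of $\log\mu_\omega(\ball(X_0,r))/\log r$. The map $\phi^\omega_t$ is an injective local diffeomorphism that sends $\mu_\omega$ to $\mu_{\theta_t\omega}$. Both quantities are therefore invariant under $\Theta$, and so almost surely constant.

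\subsection{The upper bound}

This half needs no non-degeneracy, and it follows the covering idea of \cite{DO80,Led81}. We give the proof because the state space is not compact and the constants in Lemma~\ref{lem:local} are unbounded.

\begin{proposition}\label{prop:upper}
One has $\overline d\le D_{\mathrm{KY}}$.
\end{proposition}

\begin{proof}
It suffices to show that
\begin{equation}\label{e:upper}
\overline d\le\frac1\ell\sum_{j=1}^n(\lambda_j+\ell)_+\qquad\text{for every }\ell>0\;.
\end{equation}
Indeed, if $D_{\mathrm{KY}}=n$ we let $\ell\to\infty$. Otherwise, with $k=\lfloor D_{\mathrm{KY}}\rfloor$, one has $\lambda_{k+1}<0$, and for $\ell=-\lambda_{k+1}$ the right hand side equals $k+\Lambda(k)/\ell=D_{\mathrm{KY}}$.

Fix $N$ and $\eps>0$. For $m\ge1$ and $0\le k\le m$, set
\[
t_k=(k-m)N\;,\qquad r_k=e^{-\eps m-\ell Nk}\;.
\]
Let $\mathcal P_k$ be a partition of $\R^n$ into cubes of side $r_k$, and let $C_k\in\mathcal P_k$ contain $X_{t_k}$. For $C\in\mathcal P_k$, let $n_k(C)$ be the number of cubes of $\mathcal P_{k+1}$ that meet $\phi^\omega_{t_k,t_{k+1}}(C)$. Finally, let $p$ be the probability measure with density proportional to $(1+|x|)^{-n-1}$, and set
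\[
w_m=p(C_0)\prod_{k<m}n_k(C_k)^{-1}\;.
\]
For fixed $\omega$, the values of $w_m$ over all possible sequences $(C_0,\dots,C_m)$ add up to at most $1$. Each sequence occurs with conditional probability at most $\mu_\omega(C_m)$. Therefore $\P(\mu_\omega(C_m)\le m^{-2}w_m)\le m^{-2}$. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{e:Kraft}
\mu_\omega(C_m)>m^{-2}w_m\qquad\text{for all large }m\;.
\end{equation}

It remains to bound $w_m$ from below. Since $\log\rho_N$ is integrable, $\max_k|\log\rho_N\circ\Theta_{t_k}|=o(m)$ almost surely, while $r_k\le e^{-\eps m}$. So for large $m$ and all $k<m$, the bound \eqref{e:loc2} applies on $C_k$ with an error of at most $r_{k+1}$. The image of $C_k$ then lies in a box whose sides are at most $M(r_k\,a_j(J_{t_k,t_{k+1}})+r_{k+1})$. Consequently
\[
\log n_k(C_k)\le g_N\circ\Theta_{t_k}\;,\qquad g_N=M+\sum_{j=1}^n\log\bigl(1+e^{\ell N}a_j(J_{0,N})\bigr)\;,
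\]
where $M$ depends only on $n$. Similarly $\log(1+|X_{t_0}|)=o(m)$, so that $-\log p(C_0)\le n\eps m+o(m)$.

Let $\bar g_N$ be the conditional expectation of $g_N$ given the $\Theta_N$-invariant sets. Birkhoff's theorem and \eqref{e:Kraft} give
\[
\limsup_{m\to\infty}-\frac1m\log\mu_\omega(C_m)\le n\eps+\bar g_N\;.
\]
The cube $C_m$ is contained in $\ball(X_0,\sqrt n\,e^{-m(\eps+\ell N)})$, and these radii form a geometric sequence. Hence $\overline d\le(n\eps+\bar g_N)/(\eps+\ell N)$ almost surely. Take expectations and let $\eps\to0$, then $N\to\infty$. By \eqref{e:Kingman}, we obtain \eqref{e:upper}.
\end{proof}

\subsection{A cloud of solutions}

For the rest of this section, Assumption~\ref{ass:Hor} holds and $s\in(0,n)$ is not an integer. For a probability measure $\nu$ on $\R^n$, define the potential
\[
\mathcal I(\nu,x)=1+\int|x-y|^{-s}\,\nu(dy)\;.
\]
If a set $C$ contains a point $x$ with $\mathcal I(\nu,x)\le R$, then $\nu(C)\le R(\diam C)^s$. Thus, for every Borel set $C$,
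\begin{equation}\label{e:Frostman}
\nu\bigl(C\cap\{\mathcal I(\nu,\cdot)\le R\}\bigr)\le R\,(\diam C)^s\;.
\end{equation}

We cannot work with $\mathcal I(\mu_\omega,X_0)$ directly, since its finiteness is what has to be proved. Instead, we surround $X_t$ by a cloud that is initially smooth, obtained by forgetting finitely many coordinates of the noise on $[0,1]$. For $t\ge1$, let
\[
\nu_t^{\omega,x}=\text{image of $\kappa$ under }\xi\mapsto\phi_t^{\omega+\xi}(x)\;.
\]
Let $\zeta$ have law $\kappa$ and be independent of $(\omega,X_0)$, and set
\[
\nu_t=\nu_t^{\omega-\zeta,X_0}\;,\qquad I_t=\mathcal I(\nu_t,X_t)\;.
\]
Then $\nu_t$ is adapted at time $t$, and $\nu_u=(\phi^\omega_{t,u})_*\nu_t$ for $u\ge t\ge1$. On $G$, the measure $\nu_1$ has a bounded density by Proposition~\ref{prop:G}(a) and (b). Since $s<n$, this gives
\begin{equation}\label{e:start}
I_1\le M\qquad\text{on }G\;.
\end{equation}

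The purpose of $\zeta$ is to make $X_t$ a typical point of the cloud, rather than its centre. This is what the next proof uses.

\begin{proposition}\label{prop:diverge}
If $\underline d<s$, then $\P(G\cap\{I_t\le R\})\to0$ as $t\to\infty$, for every $R>0$.
\end{proposition}

\begin{proof}
Fix $\eps>0$ and $s'\in(\underline d,s)$. Call a finite family of open balls with rational centres and radii \emph{thin} if the $s$-th powers of their diameters add up to less than $\eps$.

Almost surely, $\mu_\omega$-almost every $x$ satisfies $\mu_\omega(\ball(x,r))\ge r^{s'}$ for arbitrarily small $r$. By the Vitali covering lemma, these points form a set of vanishing $s$-dimensional Hausdorff measure. So there is a thin family whose union has $\mu_\omega$-measure greater than $1-\eps$. There are only countably many thin families, and we select the first suitable one. This choice is $\F_0$-measurable. Outside an event of probability $\eps$, it agrees with a choice that depends only on the increments on $[-\tau,0]$, for some deterministic $\tau$.

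By stationarity, for every $t\ge\tau+1$ we obtain a random set $S(\omega)$, the union of a thin family, with
\[
\P(X_t\notin S(\omega))\le2\eps\;,\qquad S(\omega+\xi)=S(\omega)\quad\text{for all }\xi\in E\;.
\]
Set $T(\omega,x)=S(\omega)\cap\{\mathcal I(\nu_t^{\omega,x},\cdot)\le R\}$. By \eqref{e:Frostman}, $\nu^{\omega,x}_t(T(\omega,x))\le R\eps$. Now condition on $\zeta=\xi$ and apply Proposition~\ref{prop:G}(c) with this same $\xi$:
\begin{align*}
\P\bigl(G\cap\{X_t\in S(\omega),\ I_t\le R\}\bigr)
&=\int\P\bigl(G\cap\{\phi_t^\omega(X_0)\in T(\omega-\xi,X_0)\}\bigr)\,\kappa(d\xi)\\
&\le M\int\P\bigl(\phi_t^{\omega+\xi}(X_0)\in T(\omega,X_0)\bigr)\,\kappa(d\xi)\\
&=M\,\E\,\nu_t^{\omega,X_0}\bigl(T(\omega,X_0)\bigr)\le MR\eps\;.
\end{align*}
Thus $\P(G\cap\{I_t\le R\})\le(2+MR)\eps$ for all $t\ge\tau+1$, and $M$ does not depend on $\eps$.
\end{proof}

\subsection{Proof of the main result, Theorem~\ref{thm:main}}

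\begin{proposition}\label{prop:drift}
If $\Lambda(s)>0$, then $\limsup_{t\to\infty}\P(G\cap\{I_t\le R\})>0$ for some $R>0$.
\end{proposition}

\begin{proof}
Suppose not, so that $I_t\to\infty$ in probability on $G$. Let $c=\Lambda(s)/2$, let $N$ be an integer to be chosen below, and set
\[
t_k=1+kN\;,\qquad L_k=\log I_{t_k}\ge0\;,\qquad J_k=J_{t_k,t_{k+1}}\;.
\]
When $I_{t_k}$ is finite, let $\pi_k$ be the probability measure on $\S$ obtained by normalising the image of $|y-X_{t_k}|^{-s}\nu_{t_k}(dy)$ under $y\mapsto(y-X_{t_k})/|y-X_{t_k}|$. Otherwise, let $\pi_k$ be uniform. Then $\pi_k$ is adapted at time $t_k$. Set
\[
q_k=\int_\S|J_kv|^{-s}\,\pi_k(dv)\;,\qquad Y_k=s\log^+\|J_k^{-1}\|\;,\qquad U_k=1+2^s(\rho_N\circ\Theta_{t_k})^{-3s}\;,
\]
and note that $\log q_k\le Y_k$. Raising \eqref{e:loc3} to the power $-s$ and integrating against $\nu_{t_k}$ gives
\[
I_{t_{k+1}}\le U_k+2^sq_k\,I_{t_k}\;.
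\]
Together with \eqref{e:start}, this shows that every $L_k$ is integrable on $G$. Replacing $q_k$ by $\max(q_k,e^{-cN})$ and taking logarithms, we also obtain, on $G$,
\[
L_{k+1}-L_k\le s\log2-cN+\one_{\{q_k>e^{-cN}\}}(cN+Y_k)+\log\bigl(1+e^{cN}U_k/I_{t_k}\bigr)\;.
\]

Consider the term containing the indicator. By Theorem~\ref{thm:contraction} and stationarity, $\P(q_k>e^{-cN})\to0$ as $N\to\infty$, uniformly in $k$. The law of $Y_k$ does not depend on $k$, and the variables $Y_k/N$ are uniformly integrable by \eqref{e:Kingman}. The expectation of this term is therefore $o(N)$, uniformly in $k$. Since $\P(G)>0$, we can fix $N$ such that, for all $k$,
\[
\E\bigl[\one_G(L_{k+1}-L_k)\bigr]\le-1+\E\Bigl[\one_G\log\bigl(1+e^{cN}U_k/I_{t_k}\bigr)\Bigr]\;.
\]
The $U_k$ are identically distributed, so the last integrand tends to $0$ in probability as $k\to\infty$. It is bounded by $\log(1+e^{cN}U_k)$, and these variables are integrable and identically distributed. Its expectation therefore tends to $0$. It follows that $\E[\one_GL_k]\to-\infty$, which is absurd since $L_k\ge0$.
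\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:upper}, $0\le\underline d\le\overline d\le D_{\mathrm{KY}}$. If $\lambda_1<0$, then $D_{\mathrm{KY}}=0$ and we are done. If $\lambda_1>0$, then the concave function $\Lambda$ is strictly positive on $(0,D_{\mathrm{KY}})$. For every non-integer $s$ in this interval, Propositions~\ref{prop:diverge} and~\ref{prop:drift} show that $\underline d\ge s$. Hence $\underline d\ge D_{\mathrm{KY}}$.
\end{proof}

\section{Examples}\label{sec:examples}

In this section the noise is additive and $H\in(0,1)$. The map $V\mapsto\tilde V$ respects Lie brackets. The span of $\bigcup_k\mathcal V_k$ is thus the lift of the ideal $\mathfrak L$ generated by $V_1,\dots,V_d$ in the Lie algebra generated by $V_0,\dots,V_d$.

\subsection{Generic drifts}

Consider
\begin{equation}\label{e:additive}
dX_t=V_0(X_t)\,dt+\sigma\,dB_t\;,\qquad d=n\;,\quad\sigma>0\;.
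\end{equation}
Any point can be steered to any other in unit time by a smooth control. By Lemma~\ref{lem:support} and stationarity, the law of $X_0$ has full support, so we may take $x_*=0$. The ideal $\mathfrak L$ contains all constant vector fields. Assumption~\ref{ass:Hor} therefore holds as soon as
\begin{equation}\label{e:span}
\R v+\{DU(0)v:U\in\mathfrak L\}=\R^n\qquad\text{for every }v\in\S\;.
\end{equation}
This condition involves neither $\sigma$ nor $H$.

Since $\partial_1^jV_0\in\mathfrak L$ for $j\ge1$, it holds whenever the matrices $\partial_1^jDV_0(0)$, $j=1,\dots,n^2$, are linearly independent. They are independent for $V_0(x)=\sum_{a,b}x_1^{c(a,b)}x_b\,e_a$, where $c$ is a bijection from $\{1,\dots,n\}^2$ to $\{1,\dots,n^2\}$. So \eqref{e:span} can fail only if a certain non-zero polynomial in the Taylor coefficients of $V_0$ at the origin vanishes. In this sense, Assumption~\ref{ass:Hor} holds for a typical drift with arbitrarily small additive noise.

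\subsection{The Lorenz equations}

We first check Assumption~\ref{ass:standing} for a class of quadratic drifts.

\begin{lemma}\label{lem:quadratic}
Let $V_1,\dots,V_d$ be constant and let $V_0(x)=\mathcal N(x,x)-Ax+F$. Here $\mathcal N$ is bilinear with $\langle x,\mathcal N(x,x)\rangle=0$, and $\langle x,Ax\rangle\ge a|x|^2$ for some $a>0$. Then ergodic invariant measures exist for every $H\in(0,1)$, and all of them satisfy Assumption~\ref{ass:standing}. Their moments are bounded uniformly over $H\in[\frac13,\frac23]$.
\end{lemma}

The proof is in the appendix. Now take \eqref{e:additive} on $\R^3$ with
\[
V_0(x,y,z)=\bigl(\alpha(y-x),\ rx-y-xz,\ xy-\beta z\bigr)\;,\qquad\alpha,\beta,r>0\;.
\]
In the variables $(x,y,z-\alpha-r)$, this drift is covered by Lemma~\ref{lem:quadratic}.

Differentiating $V_0$ and subtracting constants shows that $\mathfrak L$ contains the linear vector fields $(0,x,0)$, $(0,0,x)$ and $P=(0,-z,y)$. The first two give \eqref{e:span} when $v_1\ne0$. If $v_1=0$, then $v$ and $Pv$ span the plane $\{x=0\}$. The quadratic part of $V_0$ is $xP$, which commutes with $P$. Hence $[P,V_0]$ and $[P,[P,V_0]]$ are linear vector fields in $\mathfrak L$. Their first components are $-\alpha z$ and $-\alpha y$, so one of them maps $v$ out of that plane. This proves \eqref{e:span}.

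Theorem~\ref{thm:main} thus applies to the Lorenz equations for all values of $\alpha$, $\beta$, $r$, $\sigma$ and $H$ for which $\lambda_1\neq0$. Whenever $\lambda_1+\lambda_2>0$, the sample measures have the familiar dimension $2+(\lambda_1+\lambda_2)/|\lambda_3|$.

\subsection{The Lorenz 96 model}

The following semicontinuity property is a second consequence of Theorem~\ref{thm:contraction}.

\begin{proposition}\label{prop:lsc}
In the setting of Lemma~\ref{lem:quadratic}, suppose that the bracket condition of Assumption~\ref{ass:Hor} holds at every point. Suppose also that for $H=\frac12$ the Markov process $X$ has a unique invariant law, and let $\lambda_1^*$ be its top exponent. If $H_j\to\frac12$ and $\lambda_1^{(j)}$ is the top exponent of an ergodic invariant measure for $H_j$, then $\liminf_j\lambda_1^{(j)}\ge\lambda_1^*$.
\end{proposition}

\begin{proof}
Let $v_t=J_{0,t}e_1/|J_{0,t}e_1|$ and $g(x,v)=\langle v,DV_0(x)v\rangle$, so that $\log|J_{0,t}e_1|=\int_0^tg(X_u,v_u)\,du$. By \eqref{e:Kingman}, there are times $T_j\ge j$ such that
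\[
\lambda_1^{(j)}\ge\int g\,dm_j-\frac1j\;,
\]
where $m_j$ is the law of $(X_u,v_u)$ in the $j$-th system, averaged over $u\in[0,T_j]$. By the uniform moment bounds, any subsequence has a further subsequence along which $m_j$ converges weakly to some $m$ and $\int g\,dm_j\to\int g\,dm$. It suffices to show that $\int g\,dm\ge\lambda_1^*$.

We claim that $m$ is invariant for the lifted equation driven by Brownian motion. On $[0,1]$, write $\theta_u\omega=\bar B+\tilde B$, where $\bar B$ is the conditional mean given $\F_u$. Since $(X_u,v_u)$ is adapted at time $u$, it is independent of $\tilde B$. The Mandelbrot--Van Ness representation, see \cite[Sec.~2]{HP11}, shows that $\E|\bar B_t|^2\to0$ as $H\to\frac12$. The increments of $\bar B$ have smaller variance than those of $B$, so $\bar B\to0$ uniformly in probability by Kolmogorov's criterion. The joint law of $(X_u,v_u)$ and $\theta_u\omega|_{[0,1]}$, averaged over $u$, therefore converges to the product of $m$ and Wiener measure. The solution map is continuous for the uniform topology, and shifting the averaging interval by $t\le1$ changes $m_j$ by at most $2/T_j$ in total variation. The claim follows.

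In particular, the first marginal of $m$ is the invariant law for $H=\frac12$. Take an ergodic invariant measure for $H=\frac12$, and draw $v$ from $m(dv\,|\,X_0)$, independently of $\omega$ given $X_0$. Then $v$ is adapted at time $0$, and $\E\log|J_{0,N}v|=N\int g\,dm$ because $m$ is invariant. Apply Theorem~\ref{thm:contraction} with $\pi=\delta_v$ and $s=\frac12$, for which $\Lambda(s)=\lambda_1^*/2$. It shows that $N^{-1}\log|J_{0,N}v|\ge\lambda_1^*-2\eps$ with probability tending to one, for every $\eps>0$. These variables are uniformly integrable by \eqref{e:Kingman}, so $\int g\,dm\ge\lambda_1^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L96}]
Lemma~\ref{lem:quadratic} applies to \eqref{e:L96}. We use three facts established in \cite{BBPS22} for $n\ge7$, $q_1q_2\ne0$ and small $\eps>0$:
\begin{itemize}
\item the lifted vector fields satisfy the bracket condition at every point of $\R^n\times\S$;
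\item for $H=\frac12$, the Markov process has a unique invariant law;
\item its top exponent satisfies $\lambda_1^*/\eps\to\infty$ as $\eps\to0$.
\end{itemize}
Take $\eps$ so small that $\lambda_1^*>n(n-1)\eps/\delta$. By Proposition~\ref{prop:lsc}, the same inequality holds for the top exponent of every ergodic invariant measure, provided that $H$ is close to $\frac12$. Theorem~\ref{thm:main} then gives \eqref{e:main}.

The drift has divergence $-n\eps$, so $\Lambda(n)=-n\eps$. Since $\lambda_1+(n-1)\lambda_n\le\Lambda(n)<0$, we have $\lambda_n<0$ and $|\lambda_n|>n\eps/\delta$. On $[n-1,n]$ one has $\Lambda(s)=-n\eps+(n-s)|\lambda_n|$, which vanishes at $s=n-n\eps/|\lambda_n|\in(n-\delta,n)$.
\end{proof}

\appendix
\section{Some technical lemmas}

We begin with the two statements that were postponed in Section~\ref{sec:prelim}.

\begin{proof}[Proof of Lemma~\ref{lem:support}]
Let $K$ be a neighbourhood of $x$ and let $\mathcal U\subset\Omega_1$ be open and non-empty. Let $\CS_0\subset\CS$ be the countable group of paths with rational nodes and values. Compactly supported step functions are dense in $L^2(|\lambda|^{2H-1}d\lambda)$ on the Fourier side. It follows that $\CS_0$ is dense in the Cameron--Martin space of fBm on $[0,1]$.

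The set $\bigcup_{h\in\CS_0}(\mathcal U-h)$ is invariant under $\CS_0$ and has positive probability by (R1). For a Gaussian measure, a set that is invariant under a dense set of Cameron--Martin shifts has measure $0$ or $1$ \cite[Sec.~2.5]{Bog98}. So this set has probability one. Since $\P(X_0\in K)>0$, there is some $h\in\CS_0$ with
\[
\P\bigl(X_0\in K,\ (\omega+h)|_{[0,1]}\in\mathcal U\bigr)>0\;.
\]
By Lemma~\ref{lem:CM}, the same is true with $h=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Falconer}]
Write $a_j=a_j(A)$ and let $k<s<k+1$. The integral over $\S$ is $n-s$ times the integral over the unit ball. For every $m\le n$, the set $\{|u|\le1:|Au|\le r\}$ has volume at most $2^nr^m/(a_1\cdots a_m)$. We use this with $m=k+1$ for $r\le a_{k+1}$ and with $m=k$ otherwise:
\[
\int_{|u|\le1}|Au|^{-s}\,du\le2^ns\Bigl(\int_0^{a_{k+1}}\frac{r^{k-s}\,dr}{a_1\cdots a_{k+1}}+\int_{a_{k+1}}^\infty\frac{r^{k-s-1}\,dr}{a_1\cdots a_k}\Bigr)=\frac M{\Phi^s(A)}\;.\qedhere
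\]
\end{proof}

Next, we check that the ergodic decomposition is compatible with Definition~\ref{def:inv}.

\begin{lemma}\label{lem:components}
Almost every ergodic component of an invariant measure is an invariant measure in the sense of Definition~\ref{def:inv}.
\end{lemma}

\begin{proof}
The components have $\Omega$-marginal $\P_H$, because $\P_H$ is ergodic. Let $\mathcal G=\sigma(\F_0,X_0)$. The $\F_0$-measurability of $\mu_\omega$ is equivalent to the statement that $\omega$ has the same conditional law given $\mathcal G$ as given $\F_0$. This property survives conditioning on a sub-$\sigma$-algebra of $\mathcal G$. It is therefore enough to show that every invariant set $A$ belongs to $\mathcal G$, up to null sets.

By injectivity of the flow, $\Theta_t^{-1}\mathcal G=\sigma(\F_t,X_0)$, and these $\sigma$-algebras increase to the full one. So $\inf_{A'\in\Theta_t^{-1}\mathcal G}\P(A\triangle A')\to0$ as $t\to\infty$. By invariance of $A$ and $\P$, this infimum does not depend on $t$, and hence it vanishes for $t=0$.
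\end{proof}

Finally, we prove the a priori bound for quadratic drifts.

\begin{proof}[Proof of Lemma~\ref{lem:quadratic}]
Write $\Sigma=(V_1,\dots,V_d)$ and $\Gamma=(1+\|\omega\|_{[0,1]})^{1/\gamma}$. Let $\omega^m$ be the piecewise linear interpolation of $\omega$ on $[0,1]$ with mesh $1/m$, and set $Z=\Sigma(\omega-\omega^m)$. Then
\[
|Z|\le Mm^{-\gamma}\|\omega\|_{[0,1]}\;,\qquad|\dot\omega^m|\le m^{1-\gamma}\|\omega\|_{[0,1]}\;.
\]
The path $Y=X-Z$ solves $\dot Y=V_0(Y+Z)+\Sigma\dot\omega^m$. Since $\langle Y,\mathcal N(Y,Y)\rangle=0$,
\[
\frac d{dt}|Y|\le-(a-M|Z|)\,|Y|+M\bigl(1+|Z|^2+|\dot\omega^m|\bigr)\;.
\]
Choose $m=\lceil M'\Gamma\rceil$, with $M'$ so large that $|Z|\le1$ and $M|Z|\le a/2$. Then $|\dot\omega^m|\le M\Gamma$, and we obtain
\begin{equation}\label{e:Lyap}
|X_t|\le e^{-at/2}|X_0|+M\Gamma\;,\qquad t\in[0,1]\;.
\end{equation}
In particular, solutions do not explode. Iterating \eqref{e:Lyap} from the remote past shows that every stationary solution satisfies $|X_0|\le M\sum_{k\ge1}e^{-ak/2}\,\Gamma\circ\theta_{-k}$. This gives moments of all orders. They are uniform over $H\in[\frac13,\frac23]$, as one sees by taking $\gamma=\frac14$.

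For existence, average the law of $\Theta_t(\omega,0)$ over $t\in[0,T]$. These averages have $\Omega$-marginal $\P_H$ and are tight by \eqref{e:Lyap}. Their limit points as $T\to\infty$ are $\Theta$-invariant, because $\Theta_t$ is continuous. Each average satisfies
\[
\E\bigl[f(\omega)g(x)\bigr]=\E\bigl[\E_H(f\,|\,\F_0)\,g(x)\bigr]
\]
for bounded measurable $f$ and bounded continuous $g$, where $\E_H$ is expectation under $\P_H$. The $\Omega$-marginal is fixed, so we can approximate bounded measurable functions of $\omega$ by continuous ones in $L^1(\P_H)$, and the identity passes to the limit. The limit is thus an invariant measure in the sense of Definition~\ref{def:inv}. Lemma~\ref{lem:components} provides an ergodic one.
\end{proof}

\end{document}
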